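\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Ent}{\operatorname{Ent}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title[Vertex--facet incidences of four-dimensional polytopes]{On the number of vertex--facet incidences of four-dimensional polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Convex polytopes, fatness, point--hyperplane incidences, bichromatic closest pairs, relative neighbourhood graph}
\subjclass[2020]{52B05, 52B11, 52C10, 52C45}

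\begin{abstract}
We prove that a convex $4$-polytope with $n$ vertices and $m$ facets has at most $C_\ep(n+m)^{1+\ep}$ vertex--facet incidences, for every $\ep>0$. This lowers the exponent $4/3$ of Edelsbrunner \& Sharir to its optimal value, and shows that the fatness of $4$-polytopes grows more slowly than any power of the number of vertices. In a minimal counter-example the incidence graph would be an expander, which forces a fixed proportion of the facets to meet a single two-dimensional plane. Such facets are stacked in a linear order, and an exclusion lemma for their second differences prevents them from sharing vertices in many directions at once. As applications, $n$ points in $\R^3$ determine $O(n^{1+\ep})$ bichromatic closest pairs, and their relative neighbourhood graph has $O(n^{1+\ep})$ edges.
\end{abstract}

\maketitle

\section{Introduction and main results}

The face numbers of three-dimensional convex polytopes have been understood since the work of Steinitz. In particular, Euler's relation expresses the number of edges in terms of the numbers of vertices and facets. In dimension four, where we write $f_k$ for the number of $k$-dimensional faces, the corresponding relation $f_0-f_1+f_2-f_3=0$ gives no such control, and one of the principal obstacles to describing the set of $f$-vectors is the question of how large $f_1$ and $f_2$ can be when $f_0$ and $f_3$ are given -- see \cite{Bayer,ZieglerICM}.

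Eppstein, Kuperberg and Ziegler \cite{EKZ} measure this by the \emph{fatness}, $(f_1+f_2)/(f_0+f_3)$. They showed that fatness is unbounded for strongly regular cell decompositions of the $3$-sphere, while Ziegler \cite{ZieglerPPP} constructed convex polytopes whose fatness is arbitrarily close to $9$. Since every facet has a planar graph, $f_1+f_2$ is comparable to the number of incident vertex--facet pairs, so that bounding fatness is a problem in incidence geometry.

This problem had already been taken up by Edelsbrunner and Sharir \cite{ES}. They considered $n$ points and $m$ hyperplanes in $\R^4$, with all the points lying on one side of each hyperplane, and obtained the bound
\begin{equation}\label{eq:ES}
O\bigl(n^{2/3}m^{2/3}+n+m\bigr)
\end{equation}
for the number of incidences, under general-position assumptions which rule out large complete bipartite patterns. This yields the bound $O(f_0^{1/3})$ for fatness \cite{EKZ}. It also gives $O(n^{4/3})$ for the number of bichromatic closest pairs among $n$ points in $\R^3$ \cite{ES}, from which Agarwal and Matou\v{s}ek \cite{AM} deduced the same bound for the size of the relative neighbourhood graph. The familiar examples for these problems have only linear size, and, as far as we know, the exponent $4/3$ has not been improved for any of them. We refer to \cite{BMP,JT} for further background.

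Here, we show that the correct exponent is $1$ in all of these problems. Let us call a pair $(V,H)$, consisting of a finite set of points and a finite set of affine hyperplanes in $\R^4$, a \emph{configuration} if
\begin{itemize}
\item[(C1)] for each $h\in H$, the set $V$ lies in one of the two closed half-spaces bounded by $h$;
\item[(C2)] no three hyperplanes of $H$ have three points of $V$ in common.
\end{itemize}
Writing $I(V,H)$ for the number of pairs $(v,h)\in V\times H$ with $v\in h$, our main result is the following.

\begin{theorem}\label{thm:main}
For every $\ep>0$ there is a constant $C_\ep$ such that every configuration in $\R^4$ satisfies
\[
I(V,H)\le C_\ep\bigl(|V|+|H|\bigr)^{1+\ep}.
\]
\end{theorem}

\begin{remark}
Some condition like (C2) is needed, since any number of supporting hyperplanes can pass through one polygonal face.
\end{remark}

\begin{remark}
Four is the largest dimension in which the theorem holds. In $\R^5$, conditions (C1) and (C2) allow the number of incidences to be of order $(|V|+|H|)^{4/3}$ -- see Example \ref{ex:five}.
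\end{remark}

For polytopes and for distances in space, we obtain the following consequences.

\begin{theorem}\label{thm:poly}
For every $\ep>0$ there is a constant $C_\ep$ such that every convex $4$-polytope has at most $C_\ep(f_0+f_3)^{1+\ep}$ vertex--facet incidences, and has fatness
\[
\frac{f_1+f_2}{f_0+f_3}\le C_\ep f_0^{\ep}.
\]
\end{theorem}

\begin{theorem}\label{thm:dist}
For every $\ep>0$ there is a constant $C_\ep$ such that the following hold for every set $P$ of $n$ points in $\R^3$.
\begin{itemize}
\item[(i)] If each point is coloured red or blue, then at most $C_\ep n^{1+\ep}$ red--blue pairs realise the minimum red--blue distance.
\item[(ii)] The relative neighbourhood graph of $P$, in which $p$ and $q$ are adjacent when no $p'\in P$ satisfies $\max\{|p-p'|,|q-p'|\}<|p-q|$, has at most $C_\ep n^{1+\ep}$ edges.
\end{itemize}
\end{theorem}

\begin{remark}
These results determine the growth exponents, but they do not decide whether $\ep$ can be dropped. In particular, we make no claim as to whether the fatness of convex $4$-polytopes is bounded.
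\end{remark}

The plan of the paper is as follows. In Section \ref{sec:extremal}, we assume that Theorem \ref{thm:main} fails, and collect the properties of extremal counter-examples. In Section \ref{sec:planar}, we find a projection to the plane under which a fixed proportion of the hyperplanes become empty convex polygons around a common point. Section \ref{sec:proof} contains the exclusion lemma for such polygons, together with a choice of scale at which it is violated, and ends with the proofs of the three theorems and the five-dimensional example.

\section{Extremal configurations}\label{sec:extremal}

We begin by passing to a densest sub-configuration, a standard device in extremal graph theory (compare \cite{ErdosSim}), and then record what this implies for the distribution of the incidences.

\subsection{The set-up}
Suppose that Theorem \ref{thm:main} fails for some $\ep$, which we may take in $(0,1)$. This assumption remains in force until Section \ref{sec:end}. Writing $I=I(V,H)$ and $N=|V|+|H|$, there is then a sequence of configurations along which $I/N^{1+\ep}\to\infty$. Conditions (C1) and (C2) are inherited by subsets, so we may replace each member of the sequence by a non-empty sub-configuration which maximises this ratio. Since $I\le N^2$, we still have $N\to\infty$.

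We suppress the index of the sequence. Constants may depend on $\ep$ but not on the index, the symbol $o(1)$ refers to the limit along the sequence, and finitely many initial members are discarded whenever necessary.

Let $\mu$ be the uniform probability measure on the set of incident pairs in $V\times H$. For a subset $A$ of either $V$ or $H$, put $\nu(A)=|A|/N$, and let $\pi(A)$ be the proportion of incidences which involve an element of $A$. Thus $\pi$ denotes both marginals of $\mu$. Maximality says that
\begin{equation}\label{eq:max}
\mu(A\times B)\le\bigl(\nu(A)+\nu(B)\bigr)^{1+\ep}\qquad\text{for all }A\subset V,\ B\subset H.
\end{equation}
On deleting a single point or hyperplane, we see from \eqref{eq:max} that each of them takes part in at least $D:=I/N$ incidences. Hence
\begin{equation}\label{eq:degree}
\nu\le\pi,\qquad\text{and}\qquad D\to\infty.
\end{equation}

We write $V_h=V\cap h$. By (C1), each $h\in H$ is the zero set of an affine function which is non-negative on $V$. We fix such a function, up to a positive factor, and denote it by $h$ as well.

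\subsection{Expansion}

\begin{lemma}\label{lem:exp}
\textup{(i)} Let $A\subset V$ and $B\subset H$. If both of $\nu(A),\nu(B)$ are at most $b$, and one of them is at most $a$, then $\mu(A\times B)\le 8a^\ep b$. In particular, $\pi(A)\le8\nu(A)^\ep$ and $\pi(B)\le8\nu(B)^\ep$.

\textup{(ii)} Suppose that we are given disjoint subsets, called blocks, of one of the sets $V,H$, each block having $\nu$-measure at most $\delta$. Let every element of the other set select at most $k$ blocks. Then the incidences between elements and the blocks which they have selected have total $\mu$-measure at most $4k\delta^\ep$.
\end{lemma}

\begin{proof}
For (i), we may assume by symmetry that $0<|A|\le|B|$. Split $B$ into at most $2|B|/|A|$ groups of size at most $|A|$. By \eqref{eq:max}, each group contributes at most $4\nu(A)^{1+\ep}$, for a total of at most $8\nu(A)^\ep\nu(B)$.

For (ii), it suffices to treat $k=1$. Given a non-empty block $B$, split the set $A_B$ of elements selecting it into at most $|A_B|/|B|+1$ groups of size at most $|B|$. Each group contributes at most $4\nu(B)^{1+\ep}$. Since the sets $A_B$ are disjoint, the total is at most $4\delta^\ep\sum_B(\nu(A_B)+\nu(B))\le4\delta^\ep$.
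\end{proof}

In what follows, \emph{cutting} an ordered subset of $V$ or $H$ \emph{into $r$ blocks} means dividing it into at most $r$ consecutive intervals, each of $\nu$-measure at most $2/r$. This is possible as soon as $N\ge r$.

\subsection{Covering by small caps}
We need two classical results. By the theorem of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}, condition (C2) implies $I=O(N^{5/3})$. By the theorem of Haussler and Welzl \cite{HW}, there is an absolute constant $C$ such that, if $0<\delta<1/2$ and $r\ge C\delta^{-1}\log(1/\delta)$, then $r$ independent samples from a finitely supported probability measure on $\R^4$ meet all open half-spaces of measure greater than $\delta$, with probability at least $1/2$.

\begin{lemma}\label{lem:caps}
For every sufficiently small constant $\delta>0$, there are at most $\delta^{-8}$ open half-spaces $G$, each with $\pi(V\cap G)\le\delta$, which cover $V$ up to a set of $\pi$-measure $o(1)$.
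\end{lemma}

\begin{proof}
Let $R\subset V$ consist of $r=\lfloor\delta^{-2}\rfloor$ independent samples from $\pi$. If a point of $V_h$ lies in $\conv R$, then $h$ contains a point of $R$, because $h\ge0$ on $R$. The expected value of $\pi(V\cap\conv R)$ is therefore at most
\[
r\sum_{h\in H}\pi(\{h\})\,\pi(V_h).
\]
Since $I=O(N^{5/3})$, the hyperplanes with $\nu(V_h)>N^{-1/6}$ form a set of $\nu$-measure $O(N^{-1/6})$. Applying Lemma \ref{lem:exp}(i) to this set, and to $V_h$ for the remaining $h$, we find that the displayed expression is $o(1)$.

We can thus choose $R$ such that $\pi(V\cap\conv R)=o(1)$, and such that every open half-space disjoint from $R$ has $\pi$-measure at most $\delta$. Whatever its dimension, $\conv R$ is an intersection of at most $r^4$ closed half-spaces, and their complements have the required properties.
\end{proof}

\section{Reduction to a planar picture}\label{sec:planar}

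Given affine functions $X,Y$ on $\R^4$, we write $\bar v=(X(v),Y(v))$, and associate with each $h\in H$ the polygon
\[
F_h=\conv\{\bar v:v\in V_h\}\subset\R^2.
\]
These polygons will always be formed with the full set $V$, even when we later restrict attention to some of its points.

\subsection{A common interior point}
The danger at this stage is that the sets $V_h$ might behave like line segments, in the sense that a half-space almost never cuts a piece out of the middle of one of them. We first show that expansion prevents this.

\begin{proposition}\label{prop:stab}
There are a constant $c_0>0$ and affine functions $X,Y$ such that the hyperplanes $h\in H$ for which $0$ is an interior point of $F_h$ have $\pi$-measure at least $c_0$.
\end{proposition}

\begin{proof}
Fix a linear function $x$ which is injective on $V$, and write $v\prec v'$ if $x(v)<x(v')$. Choose $h$ at random according to $\pi$, and then $v_1,v_2,v_2',v_3$ independently and uniformly in $V_h$. Each of these points, paired with $h$, has law $\mu$. Set
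\[
\eta=\max_G\ \Prob\bigl(v_1\prec v_2\prec v_3,\ \ v_2\in G,\ \ v_1,v_3\notin G\bigr),
\]
where $G$ runs over all open half-spaces. We claim that $\eta$ is bounded below by a positive constant.

Let $\gamma_0=1$ and $\gamma_j=\gamma_{j-1}^3/14$. Starting with $U_0=V$, define $U_j$ to be the set of $v\in U_{j-1}$ for which
\[
\Prob\bigl(v_1,v_3\in U_{j-1},\ v_1\prec v_2\prec v_3\ \big|\ v_2=v\bigr)\ge\gamma_j.
\]
For each fixed $j$, we have $\pi(U_j)\ge\gamma_j$. Indeed, if $\pi(U_{j-1})\ge\gamma_{j-1}$, then $v_1,v_2,v_3$ all lie in $U_{j-1}$ with probability at least $\gamma_{j-1}^3$, by Jensen's inequality. Two of them coincide with probability at most $3/D=o(1)$. By symmetry, they lie in $U_{j-1}$ in increasing order with probability at least $\gamma_{j-1}^3/7=2\gamma_j$, and the case $v_2\notin U_j$ accounts for at most $\gamma_j$ of this.

Now let $G$ be any open half-space, and put $p_j=\pi(U_j\cap G)$. The definitions of $U_j$ and $\eta$ give
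\[
\gamma_jp_j\le\eta+2\,\Prob\bigl(v_2\in U_j\cap G,\ v_1\in U_{j-1}\cap G\bigr).
\]
Let $B$ be the set of $h$ for which more than a proportion $\gamma_j/4$ of $V_h$ lies in $U_{j-1}\cap G$. By \eqref{eq:degree} and Markov's inequality, $\nu(B)\le4p_{j-1}/\gamma_j$, while $\nu(U_j\cap G)\le p_j\le p_{j-1}$. By Lemma \ref{lem:exp}(i), the last probability is therefore at most
\[
\frac{\gamma_jp_j}{4}+\mu\bigl((U_j\cap G)\times B\bigr)\le\frac{\gamma_jp_j}{4}+\frac{32}{\gamma_j}\,p_j^\ep\,p_{j-1}.
\]
It follows that either $p_j\le4\eta/\gamma_j$ or $p_j^{1-\ep}\le256\,p_{j-1}/\gamma_j^2$. In both cases, $p_j\le C_j(p_{j-1}^{1+\ep}+\eta)$, with a constant $C_j$ which does not depend on $G$. Choosing $L$ with $(1+\ep)^L\ge9$ and iterating, we arrive at
\[
\pi(U_L\cap G)\le C\bigl(\pi(V\cap G)^9+\eta\bigr).
\]
Summation over the half-spaces of Lemma \ref{lem:caps} yields $\gamma_L\le C\delta+C\delta^{-8}\eta+o(1)$, and the claim follows on fixing a small $\delta$ with $C\delta\le\gamma_L/2$.

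We thus have $\eta\ge c$ for some constant $c>0$. Write a maximising half-space as $G=\{Y<0\}$. After a slight translation which does not change $V\cap G$, the function $Y$ has no zero in $V$. Conditioning on $h,v_1,v_3$ and using the Cauchy--Schwarz inequality, we see that with probability at least $c^2$ we have
\[
v_1\prec v_2\prec v_3,\qquad v_1\prec v_2'\prec v_3,\qquad v_2,v_2'\in G,\qquad v_1,v_3\notin G.
\]
Cut $(V,\prec)$ into $r$ blocks. If each $h$ selects a block containing the largest part of $V_h$, then Lemma \ref{lem:exp}(ii) shows that $v_2$ and $v_2'$ fall into the same block with probability at most $4(2/r)^\ep$. We fix $r$ so that this is at most $c^2/2$. Then there is a number $x_0$, lying strictly between the $x$-values of two consecutive blocks, such that with probability at least $c^2/(2r)$ the displayed event occurs and $x_0$ separates $x(v_2)$ from $x(v_2')$. With $X=x-x_0$, the four points then project into the four open quadrants of the $(X,Y)$-plane, so that $0$ is interior to $F_h$.
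\end{proof}

\subsection{Second differences}
The conclusion of Proposition \ref{prop:stab} is stable under small perturbations of $X$ and $Y$. We may therefore assume that $X$ has no zero in $V$, and that the \emph{slopes}
\[
t_v=Y(v)/X(v),\qquad v\in V,
\]
are distinct. Complete $X,Y$ to affine coordinates $(X,Y,z,w)$ on $\R^4$. If $F_h$ has an interior point, then $h$ is not a function of $X,Y$ alone, since such a function would vanish identically. For a generic choice of $z,w$, all these hyperplanes thus have a non-zero coefficient of $w$. After replacing $w$ with $-w$ if necessary, we obtain a set $H_1\subset H$ with $\pi(H_1)\ge c_0/2$, such that
\begin{equation}\label{eq:normal}
0\in\operatorname{int}F_h\quad\text{and}\quad h=w+\lambda_hz+y_h(X,Y)\qquad\text{for all }h\in H_1,
\end{equation}
where $\lambda_h\in\R$ and $y_h$ is affine.

The numbers $\lambda_h$ are distinct. Indeed, if $\lambda_h=\lambda_{h'}$, then $y_h-y_{h'}=h-h'$ is non-positive on $F_h$ and non-negative on $F_{h'}$, so it vanishes near $0$, and $h=h'$. We order $H_1$ according to $\lambda$, and for $h_1<h_2<h_3$ we define the \emph{second difference}
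\[
[h_1,h_2,h_3]=\frac{h_3-h_2}{\lambda_{h_3}-\lambda_{h_2}}-\frac{h_2-h_1}{\lambda_{h_2}-\lambda_{h_1}}.
\]
The variables $z$ and $w$ cancel, so this is an affine function on the $(X,Y)$-plane.

\begin{lemma}\label{lem:second}
Let $h_1<h_2<h_3$ belong to $H_1$, and let $s=[h_1,h_2,h_3]$.
\begin{itemize}
\item[(i)] We have $s\ge0$ on $F_{h_2}$. For $v\in V_{h_2}$, we have $s(\bar v)=0$ if and only if $v\in h_1\cap h_3$.
\item[(ii)] If $v\in V\cap h_1\cap h_3$, then $\bar v$ is not an interior point of $F_{h_2}$.
\end{itemize}
\end{lemma}

\begin{proof}
In the expression for $s$, the coefficients of $h_1$ and $h_3$ are positive, and that of $h_2$ is negative. Since all three functions are non-negative on $V$, this gives (i). Now $V_{h_2}$ has at least three points, so (C2) and (i) show that $s$ does not vanish identically. Hence $s>0$ in the interior of $F_{h_2}$, whereas $s(\bar v)\le0$ for $v\in V\cap h_1\cap h_3$.
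\end{proof}

\subsection{Empty polygons}

\begin{proposition}\label{prop:empty}
After replacing $(X,Y)$ with $(-X,-Y)$ if necessary, there are a constant $c_1>0$ and sets $V'\subset V$, $H'\subset H_1$ with $\mu(V'\times H')\ge c_1$, such that
\[
X(v)>0\quad\text{and}\quad\bar v\notin\operatorname{int}F_h\qquad\text{for all }v\in V',\ h\in H'.
\]
\end{proposition}

\begin{proof}
Cut $H_1$ into $r$ blocks, where $8(2/r)^\ep\le c_0/4$. For each point, discard its incidences with the first and the last block to which it is incident. By Lemma \ref{lem:exp}(ii), the remaining incidences with $H_1$ have measure at least $c_0/4$, so some block $H'$ carries at least $c_0/(4r)$ of this. Each point involved in a remaining incidence with $H'$ lies on a hyperplane from an earlier block and on one from a later block. By Lemma \ref{lem:second}(ii), its projection is not interior to any $F_h$ with $h\in H'$. Finally, we retain the points with $X>0$ or those with $X<0$, whichever carry the larger share of the incidences.
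\end{proof}

It is convenient to express this in terms of convex functions of the slope. For $h\in H'$, let $\phi_h(t)>0$ be the value at $(1,t)$ of the Minkowski functional of $F_h$, so that $(1,t)/\phi_h(t)$ is a boundary point of $F_h$. The function $\phi_h$ is convex. With $\zeta_v=1/X(v)$, Proposition \ref{prop:empty} gives
\begin{equation}\label{eq:envelope}
\zeta_v\le\phi_h(t_v)\quad\text{for all }v\in V',\ h\in H',\qquad\text{with equality if }v\in h.
\end{equation}

\section{Proof of the incidence bound}\label{sec:proof}

\subsection{The exclusion lemma}
By a \emph{frame}, we mean non-empty sets $A_1,\dots,A_K\subset V'$ and $J_0,\dots,J_6\subset H'$ with the following properties:
\begin{itemize}
\item[(F1)] for each $j<K$, all slopes in $A_j$ are smaller than all slopes in $A_{j+1}$;
\item[(F2)] for each $i<6$, all hyperplanes in $J_i$ precede all those in $J_{i+1}$;
\item[(F3)] every hyperplane in $J:=J_0\cup\dots\cup J_6$ contains a point of every $A_j$.
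\end{itemize}
A point is called \emph{persistent} if it lies on some hyperplane of each of $J_0,\dots,J_6$. Given $h_-\in J_0$, $h_0\in J_3$ and $h_+\in J_6$, we call an index $j$ \emph{active} if each of these three hyperplanes contains a persistent point of $A_j$. The three points are allowed to be different.

\begin{lemma}\label{lem:exclusion}
For any frame, and any choice of $h_-,h_0,h_+$, at most $62$ indices are active.
\end{lemma}

\begin{proof}
Suppose that there are $63$ active indices. Leaving out $1$ and $K$, and keeping every third one of the rest, we obtain $21$ active indices $j$ for which the intervals
\[
\Theta_j=\conv\{t_v:v\in A_{j-1}\cup A_j\cup A_{j+1}\}
\]
are pairwise disjoint. The shortest of these intervals has at least ten of the others on one side of it. Pairing it with the most distant of those, we find active indices $j<j'$ such that at least nine of our intervals lie between $\Theta_j$ and $\Theta_{j'}$, each of length at least $\min\{|\Theta_j|,|\Theta_{j'}|\}$. Put
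\[
t=\max\Theta_j,\qquad t'=\min\Theta_{j'},\qquad
\rho=\frac{|\Theta_j|}{|\Theta_j|+t'-t},\qquad
\rho'=\frac{|\Theta_{j'}|}{|\Theta_{j'}|+t'-t}.
\]
By construction, $\rho\rho'\le1/10$.

Let $\psi=\max_{h\in J}\phi_h$, and let $\chi$ be the affine function on $\R$ which agrees with $\psi$ at $t$ and $t'$. We first show that
\begin{equation}\label{eq:chord}
\zeta_v\ge\chi(t_v)\qquad\text{for every persistent }v\in A_j\cup A_{j'}.
\end{equation}
Let $v\in A_j$, and choose $h\in J$ through $v$. Choose also $h^*\in J$ with $\phi_{h^*}(t)=\psi(t)$ and, by (F3), a point $v^*\in A_{j+1}\cap h^*$. Then $t_v<t_{v^*}\le t<t'$. The convex function $\phi_{h^*}-\chi$ vanishes at $t$ and is non-positive at $t'$, so it is non-negative at $t_{v^*}$. By \eqref{eq:envelope},
\[
\phi_h(t_{v^*})\ge\zeta_{v^*}=\phi_{h^*}(t_{v^*})\ge\chi(t_{v^*}).
\]
Thus the convex function $\phi_h-\chi$ is non-negative at $t_{v^*}$ and non-positive at $t'$, and hence non-negative at $t_v$. Since $\phi_h(t_v)=\zeta_v$, this is \eqref{eq:chord}. The case $v\in A_{j'}$ is symmetric, with $A_{j'-1}$ in place of $A_{j+1}$.

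Next, the convex set $Q=\bigcap_{h\in J}F_h$ contains $0$, as well as the points $q=(1,t)/\psi(t)$ and $q'=(1,t')/\psi(t')$. With an affine function $s=a_0+a_1X+a_2Y$, we associate the affine function of one variable $\tilde s(u)=a_0\chi(u)+a_1+a_2u$. Then
\begin{equation}\label{eq:ends}
\tilde s(t)=\psi(t)\,s(q),\qquad\tilde s(t')=\psi(t')\,s(q'),
\end{equation}
and
\begin{equation}\label{eq:point}
\zeta_v\,s(\bar v)=\tilde s(t_v)+s(0)\bigl(\zeta_v-\chi(t_v)\bigr)\qquad\text{for all }v\in V'.
\end{equation}
Suppose that $s\ge0$ on $Q$, and that $s(\bar v)=0$ for a persistent $v\in A_j$. Then $\tilde s(t_v)\le0$, by \eqref{eq:chord} and \eqref{eq:point}, while $\tilde s(t')\ge0$. Interpolating between $t_v$ and $t'$, we get
\begin{equation}\label{eq:contract}
\tilde s(t)\le\frac{t-t_v}{t'-t_v}\,\tilde s(t')\le\rho\,\tilde s(t').
\end{equation}

Now let $S=[h_-,h_0,h_+]$. We apply \eqref{eq:contract} to the three functions $s_1,s_2,s_3$ which Lemma \ref{lem:tent} below provides for the index $j$. In view of \eqref{eq:ends}, this gives
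\[
0\le\tilde S(t)\le\sum_{i=1}^3\tilde s_i(t)\le\rho\sum_{i=1}^3\tilde s_i(t')\le3\rho\,\tilde S(t').
\]
The same argument for the index $j'$ gives $0\le\tilde S(t')\le3\rho'\tilde S(t)$. Since $9\rho\rho'<1$, the function $\tilde S$ vanishes at $t$ and $t'$, and therefore identically.

Finally, by (F3), there are at least nine points $v\in V'\cap h_0$ with $t<t_v<t'$. For each of them, convexity gives $\zeta_v=\phi_{h_0}(t_v)\le\chi(t_v)$, so that $S(\bar v)\le0$ by \eqref{eq:point}. By Lemma \ref{lem:second}(i), all these points lie on $h_-$, $h_0$ and $h_+$, which contradicts (C2).
\end{proof}

\begin{lemma}\label{lem:tent}
Consider a frame and hyperplanes $h_-,h_0,h_+$ as above, and put $Q=\bigcap_{h\in J}F_h$ and $S=[h_-,h_0,h_+]$. If $j$ is active, then there are affine functions $s_1,s_2,s_3$ on $\R^2$, each vanishing at the projection of some persistent point of $A_j$, such that
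\[
0\le s_i\le S\le s_1+s_2+s_3\quad\text{on }Q,\qquad i=1,2,3.
\]
\end{lemma}

\begin{proof}
List the hyperplanes of $J$ as $g_1<\dots<g_M$, and put $\sigma_k=[g_{k-1},g_k,g_{k+1}]$ for $1<k<M$. These functions are non-negative on $Q$, by Lemma \ref{lem:second}(i). We identify each hyperplane of $J$ with its value of $\lambda$, and for $a<b<c$ in $J$ we let $T_{a,b,c}$ be the tent function on $\R$ which equals $1$ at $b$, vanishes outside $(a,c)$, and is affine on $[a,b]$ and $[b,c]$. Summation by parts gives
\begin{equation}\label{eq:tent}
[a,b,c]=\sum_{k=2}^{M-1}T_{a,b,c}(g_k)\,\sigma_k.
\end{equation}

Choose persistent points $v_-,v_0,v_+\in A_j$ on $h_-,h_0,h_+$, respectively. Then choose hyperplanes $a_-\in J_2$, $b_-\in J_4$ through $v_-$, hyperplanes $a_0\in J_1$, $b_0\in J_5$ through $v_0$, and hyperplanes $a_+\in J_2$, $b_+\in J_4$ through $v_+$. With $T=T_{h_-,h_0,h_+}$, define
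\[
T_1=T(a_-)\,T_{h_-,a_-,b_-},\qquad T_2=T_{a_0,h_0,b_0},\qquad T_3=T(b_+)\,T_{a_+,b_+,h_+}.
\]
Each $T_i$ agrees with $T$ at its peak and is supported in $[h_-,h_+]$, where $T$ is concave. Hence $0\le T_i\le T$. On $[h_-,a_-]$, we have $T_1=T$. On $[a_-,h_0]$, the functions $T_1+T_2$ and $T$ are both affine, and the former is at least the latter at both end-points. Arguing in the same way to the right of $h_0$, we obtain $T\le T_1+T_2+T_3$ everywhere.

By \eqref{eq:tent}, the functions
\[
s_1=T(a_-)\,[h_-,a_-,b_-],\qquad s_2=[a_0,h_0,b_0],\qquad s_3=T(b_+)\,[a_+,b_+,h_+]
\]
therefore satisfy the required inequalities on $Q$. They vanish at $\bar v_-$, $\bar v_0$ and $\bar v_+$, respectively.
\end{proof}

\subsection{Choice of scale}
Expansion guarantees that the hyperplanes through a typical point are spread out, along the order of $H'$, on a positive proportion of all scales. We need one scale at which this happens for many of the sets $A_j$ simultaneously, and we find it by the usual averaging argument based on the chain rule for the Shannon entropy, $\Ent$. Logarithms are natural.

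\begin{lemma}\label{lem:scale}
There are a frame and hyperplanes $h_-\in J_0$, $h_0\in J_3$, $h_+\in J_6$ for which at least $63$ indices are active.
\end{lemma}

\begin{proof}
Fix integers $W$ and $K$, in this order, such that
\begin{equation}\label{eq:WK}
\frac\ep4\log W\ge3,\qquad K\Bigl(\frac{\ep}{4W^8}\Bigr)^3\ge63.
\end{equation}

\emph{The sets $A_j$.} Order $V'$ by slope and cut it into $r$ blocks, where $4K(2/r)^\ep\le c_1/3$. Put $\kappa=c_1/(3r)$, and call a block \emph{heavy} for $h\in H'$ if it contains at least $\kappa D$ points of $h$. The number of incidences between hyperplanes of $H'$ and blocks which are not heavy for them is at most $Nr\kappa D=c_1I/3$. By Lemma \ref{lem:exp}(ii), the hyperplanes with fewer than $K$ heavy blocks have incidences of measure at most $c_1/3$ with those blocks. Consequently, the hyperplanes of $H'$ with at least $K$ heavy blocks have $\pi$-measure at least $c_1/3$, and hence $\nu$-measure at least $(c_1/24)^{1/\ep}$. By the pigeonhole principle, there are a constant $c_2>0$, a set $H''\subset H'$ with $\nu(H'')\ge2c_2$, and blocks $A_1,\dots,A_K$, listed in increasing order, which are heavy for every $h\in H''$.

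\emph{The scale.} Fix an integer $k\ge1$ with $W^{k\ep/2}\ge4/(c_2\kappa)$. After discarding fewer than $W^k$ hyperplanes, we may assume that $W^k$ divides $|H''|$, and that $\nu(H'')\ge c_2$. Divide $H''$ into $W^k$ consecutive intervals of equal size, labelled in lexicographic order by the elements of $\{1,\dots,W\}^k$.

Choose $h$ uniformly in $H''$, let $\xi=(\xi_1,\dots,\xi_k)$ be the label of its interval, and choose $u_j$ uniformly in $A_j\cap h$. The pair $(u_j,h)$ equals any given incident pair with probability at most $1/(c_2N\kappa D)$, so its law is bounded by $\mu/(c_2\kappa)$. If each point $v$ selects an interval which is most likely given $u_j=v$, then Lemma \ref{lem:exp}(ii) shows that
\[
\sum_v\max_\omega\,\Prob(u_j=v,\ \xi=\omega)\le\frac{4W^{-k\ep}}{c_2\kappa}\le W^{-k\ep/2}.
\]
The entropy of a distribution is at least minus the logarithm of its largest atom. Together with Jensen's inequality and the chain rule, this gives
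\[
\sum_{i=1}^k\Ent(\xi_i\mid u_j,\xi_1,\dots,\xi_{i-1})=\Ent(\xi\mid u_j)\ge\frac\ep2\,k\log W
\]
for every $j$. Averaging over $j$, we can fix an index $i$ and a value of $(\xi_1,\dots,\xi_{i-1})$ such that, conditionally on this value,
\begin{equation}\label{eq:entropy}
\frac1K\sum_{j=1}^K\Ent(\xi_i\mid u_j)\ge\frac\ep2\log W.
\end{equation}
All probabilities below are conditioned in this way. Thus $h$ is uniform in an interval of $H''$, which is divided by the value of $\xi_i$ into $W$ consecutive \emph{windows} of equal size.

\emph{The sets $J_0,\dots,J_6$.} Call a window \emph{popular} for a possible value $v$ of $u_j$ if, given $u_j=v$, it contains $h$ with probability at least $W^{-2}$. The unpopular windows have total conditional probability at most $1/W$. If $v$ has at most six popular windows, then
\[
\Ent(\xi_i\mid u_j=v)\le\log7+\frac{\log W}{W}\le3,
\]
while this entropy is at most $\log W$ for every $v$. By \eqref{eq:WK} and \eqref{eq:entropy}, the probability that $u_j$ has at least seven popular windows is thus at least $\ep/4$, on average over $j$. Hence there are windows $J_0,\dots,J_6$, listed in increasing order, such that the probabilities $p_j$ that all seven are popular for $u_j$ satisfy
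\[
\frac1K\sum_{j=1}^Kp_j\ge\frac{\ep}{4W^7}.
\]
These windows and the sets $A_j$ form a frame, and a point for which all seven windows are popular is persistent.

For each of the seven windows, the probability that it contains $h$ and that $u_j$ is persistent is at least $p_jW^{-2}$. As the window itself has probability $1/W$, a proportion at least $p_j/W$ of its hyperplanes contain a persistent point of $A_j$. If $h_-,h_0,h_+$ are chosen independently and uniformly in $J_0,J_3,J_6$, then the expected number of active indices is at least
\[
\sum_{j=1}^K\Bigl(\frac{p_j}{W}\Bigr)^3\ge K\Bigl(\frac{\ep}{4W^8}\Bigr)^3\ge63.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:end}
Lemmas \ref{lem:exclusion} and \ref{lem:scale} contradict each other for all sufficiently late members of the sequence introduced in Section \ref{sec:extremal}. Hence no such sequence exists, and the theorem follows.\qed

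\subsection{Proof of Theorem \ref{thm:poly}}
Three distinct facets of a $4$-polytope meet in a face of dimension at most one, so the vertices and the facet hyperplanes form a configuration. Theorem \ref{thm:main} thus bounds the number $I$ of vertex--facet incidences. A facet with $k$ vertices has fewer than $3k$ edges and fewer than $2k$ two-dimensional faces. Since each edge lies in at least three facets, and each two-dimensional face in two, we have $f_1+f_2\le2I$. Finally, $f_0+f_3\le f_0^2$ by the Upper Bound Theorem, and the bound on the fatness follows from Theorem \ref{thm:main} with $\ep/2$ in place of $\ep$.\qed

\subsection{Proof of Theorem \ref{thm:dist}}
The reductions are essentially those of \cite{ES} and \cite{AM}, and we include them for completeness.

For (i), let $d>0$ be the minimum red--blue distance. Lift each blue point $p$ to $(p,|p|^2)\in\R^4$. For a red point $q$, the expression $|p-q|^2-d^2$ is an affine function of the lifted point, which is non-negative on all lifted blue points, and whose zeros correspond to closest pairs. Distinct red points give distinct hyperplanes. Three distinct spheres of radius $d$ have at most two points in common, so (C2) holds, and Theorem \ref{thm:main} applies.

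For (ii), cover $\R^3\setminus\{0\}$ by a fixed number of open cones $\Gamma=\{\ell_1>0,\ \ell_2>0,\ \ell_3>0\}$, with $\ell_k$ linear, each of angular diameter less than $60^\circ$. It is enough to count the edges $pq$ with $q-p$ in one such cone. For each $k$, number the distinct values of $\ell_k$ on $P$ in increasing order, using binary strings of a common length $O(\log n)$. Given a triple of strings $\omega=(\omega_1,\omega_2,\omega_3)$, let $A_\omega$ consist of the points whose $k$-th string begins with $\omega_k0$ for each $k$, and let $B_\omega$ consist of those whose $k$-th string begins with $\omega_k1$ for each $k$. The products $A_\omega\times B_\omega$ partition the pairs $(p,q)$ with $q-p\in\Gamma$, and
\[
\sum_\omega\bigl(|A_\omega|+|B_\omega|\bigr)=O(n\log^3n).
\]

If $(p,q)\in A_\omega\times B_\omega$ is an edge, then $q$ is a nearest point of $B_\omega$ to $p$. Indeed, if $q'\in B_\omega$ were strictly nearer, then the angle condition would give $|q-q'|<|p-q|$ as well. Likewise, $p$ is a nearest point of $A_\omega$ to $q$. The edges of length $d$ in $A_\omega\times B_\omega$ are therefore closest pairs between
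\[
\{p\in A_\omega:\operatorname{dist}(p,B_\omega)=d\}\quad\text{and}\quad\{q\in B_\omega:\operatorname{dist}(q,A_\omega)=d\}.
\]
These sets are disjoint for different $d$. By part (i), the product $A_\omega\times B_\omega$ thus contains at most $C_{\ep/2}\,n^{\ep/2}(|A_\omega|+|B_\omega|)$ edges, and summing over $\omega$ completes the proof.\qed

\subsection{Counter-example in dimension five}
The dimension entered our argument decisively in \eqref{eq:normal}, where a single parameter $\lambda$ put the hyperplanes in a linear order. With one more coordinate this order is lost, and so is the theorem, as is shown by the following lifting, which was used by Erickson \cite{Erickson}.

\begin{example}\label{ex:five}
Consider the $2k^3$ points of $\{1,\dots,k\}\times\{1,\dots,2k^2\}$, and the $k^3$ lines $y=ax+b$ with integers $1\le a\le k$ and $1\le b\le k^2$. They have $k^4$ incidences. Lift each point $(x,y)$ to $(x,y,x^2,xy,y^2)\in\R^5$. The expression $(y-ax-b)^2$ is an affine function of the lifted point, and is non-negative, so each line gives a hyperplane satisfying (C1). The incidences are unchanged, and hence (C2) holds too. We obtain $N=3k^3$ points and hyperplanes with $(N/3)^{4/3}$ incidences.
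\end{example}

\end{document}
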